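\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\RR}{R}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\LL}{L}
\DeclareMathOperator{\Ldim}{Ldim}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
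\setlist[enumerate]{label=(\roman*)}

\title{Optimal counter-examples to the\\ probabilistic universal graph conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hambardzumyan, Hatami, and Hatami refuted the Probabilistic Universal Graph Conjecture with a stable hereditary family of factorial speed whose randomized communication complexity is $\Theta(\log n)$. We determine the optimal trade-off between these two quantities. For every unbounded $f$ satisfying a mild regularity condition, the largest randomized communication complexity of a stable hereditary family of speed $n!\,O(f(n))^n$ is $(1+o(1))\log r$, where $r=f(n/r)$. In particular, there are counter-examples at every speed $n!\,\omega(1)^n$, and there are none at speed $n!\,O(1)^n$.

We also show that stable hereditary families of factorial speed can require probabilistic universal graphs with $2^{\Omega(\sqrt n\log n)}$ vertices. This is optimal: every hereditary family of at most factorial speed has adjacency labels of $O(\sqrt n\log n)$ bits, which answers a question of Alon.
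\end{abstract}

\section{Introduction}

A Boolean matrix $M$ describes a task for two players. Alice holds a row $u$, Bob holds a column $v$, and they wish to learn $M(u,v)$ while exchanging few bits. A deterministic protocol for this task is a binary tree in which every internal node specifies the speaker and the bit to be sent, and every leaf specifies an output. Its cost is its depth. A public-coin randomized protocol is a distribution over such trees, and $\RR(M)$ is the least cost of one that is correct with probability at least $2/3$ on every input.

By a \emph{submatrix} of $M$ we mean a matrix $M[X,Y]$, where $X$ and $Y$ are sequences of distinct rows and distinct columns, listed in any order. A family $\cC$ of Boolean matrices is \emph{hereditary} if it is closed under taking submatrices, and the \emph{closure} of a set of matrices is the family of all their submatrices. We write $\cC_{a,b}$ for the set of $a\times b$ members of $\cC$, and $\RR_\cC(n)$ for the maximum of $\RR(M)$ over $M\in\cC_{n,n}$.

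Two obstructions to $\RR_\cC(n)=O(1)$ are well known. The first is the presence of the Greater-Than matrices, given by $\GT_k(i,j)=1$ exactly when $1\le i\le j\le k$. A family is \emph{stable} if, for some $k$, none of its members has $\GT_k$ as a submatrix. The second is size: constant cost forces $|\cC_{n,n}|\le 2^{O(n\log n)}$, in which case $\cC$ is said to have \emph{at most factorial speed}. Harms, Wild, and Zamaraev proposed that there is no other obstruction.

\begin{conjecture}[Probabilistic Universal Graph Conjecture~\cite{HWZ}]\label{conj:PUG}
Every stable hereditary family $\cC$ of at most factorial speed satisfies $\RR_\cC(n)=O(1)$.
\end{conjecture}

Hambardzumyan, Hatami, and Hatami~\cite{HHH} disproved this with a stable sequence of $n\times n$ matrices $M_n$ whose closure has at most factorial speed, and for which $\RR(M_n)=\lfloor 10^{-3}\log n\rfloor$ when $n$ is large. Their theorem leaves open how slowly a counter-example can grow, and how much communication a given speed allows. We answer both questions.

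A \emph{growth function} is a continuous non-decreasing function $f:[1,\infty)\to[2,\infty)$. We say that $\cC$ has \emph{growth} $O(f)$ if there is a constant $C\ge1$ such that
\[
|\cC_{a,b}|\le a!\,b!\,\bigl(Cf(a+b)\bigr)^{a+b}\qquad\text{for all }a,b\ge 1.
\]
Equivalently, the associated family of bipartite graphs has \emph{speed} $k!\,O(f(k))^k$, where the speed counts labeled graphs on $k$ vertices. Polynomial growth implies at most factorial speed, and for closures of square matrices the two notions coincide. Families of growth $O(1)$ are called \emph{small}. For $n\ge f(1)$, define $m=m_f(n)$ and $r=r_f(n)$ by
\begin{equation}\label{eq:r}
m\,f(m)=n,\qquad r=f(m)=n/m.
\end{equation}
We call $f$ \emph{regular} if $\log f(x)/\log x$ is non-increasing for large $x$. Only large values of $x$ matter, so we may speak of regular functions such as $x^\alpha$, $2^{\sqrt{\log x}}$, and $\log\log x$.

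\begin{theorem}[Main Theorem]\label{thm:main}
Let $f$ be a growth function, and let $r=r_f(n)$.
\begin{enumerate}
\item If $f$ is regular, there is a stable sequence of $n\times n$ Boolean matrices $M_n$ whose closure has growth $O(f)$, and such that $\RR(M_n)\ge \log r-O(1)$.
\item Every stable hereditary family $\cC$ of growth $O(f)$ satisfies $\RR_\cC(n)\le \log r+O(\sqrt{\log r})$.
\end{enumerate}
\end{theorem}

For example, at speed $2^{O(k)}k^{ck}$ with $c>1$, the largest possible complexity is
\[
\bigl(1-1/c+o(1)\bigr)\log n .
\]
If $f$ is regular, unbounded, and $f(x)=x^{o(1)}$, then it is $(1+o(1))\log f(n)$. The theorem also locates the exact speed at which Conjecture~\ref{conj:PUG} starts to fail. No regularity is needed here.

\begin{corollary}\label{cor:threshold}
Let $f$ be a growth function. Conjecture~\ref{conj:PUG} holds for all families of growth $O(f)$ if and only if $f$ is bounded.
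\end{corollary}

The conjecture was originally phrased in terms of universal graphs, and it is natural to measure its failure in those terms too. An \emph{$s$-bit sketch} for a set of matrices consists of a single decoder $U:\{0,1\}^s\times\{0,1\}^s\to\{0,1\}$ and, for each matrix $M$ in the set, a joint distribution of $s$-bit labels $\phi(u)$ and $\psi(v)$ for its rows and columns, such that
\[
\Pr\bigl[U(\phi(u),\psi(v))=M(u,v)\bigr]\ge 2/3\qquad\text{for all }u,v.
\]
The matrix $U$ is the \emph{probabilistic universal graph}. Let $\SK_\cC(n)$ be the least such $s$ for $\cC_{n,n}$. Let $\LL_\cC(n)$ be the least $s$ when the labels are deterministic, that is, the optimal length of adjacency labels. Clearly $\RR_\cC(n)-1\le\SK_\cC(n)\le \LL_\cC(n)$. Moreover, $\SK_\cC$ is bounded if and only if $\RR_\cC$ is~\cite{HWZ}.

\begin{theorem}\label{thm:size}
\leavevmode
\begin{enumerate}
\item For every $c>2$, there is a stable hereditary family $\cC$ of growth $O(x^{c-1})$ with $\SK_\cC(n)=\Omega(\sqrt n\log n)$.
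\item Every hereditary family $\cC$ of at most factorial speed satisfies $\LL_\cC(n)=O(\sqrt n\log n)$.
\item Let $f$ be regular with $f(x)=O(x)$, and let $r=r_f(n)$. Every stable hereditary family of growth $O(f)$ has $\SK_\cC(n)=O(r\log^2 r)$, and some such family has $\SK_\cC(n)=\Omega(r)$.
\end{enumerate}
\end{theorem}

Thus at speed $2^{O(k)}k^{ck}$, the worst sketch size of a stable family is $n^{1-1/c+o(1)}$ for $1<c\le2$, and it is $\Theta(\sqrt n\log n)$ for every $c>2$. The upper bounds apply to graph families that need not be bipartite (Proposition~\ref{prop:graphs}). We have not determined the second-order term in Theorem~\ref{thm:main}, nor the logarithmic factors in Theorem~\ref{thm:size}~(iii).

In Section~\ref{sec:main} we reduce these results to four theorems, which are proved in Sections~\ref{sec:random}--\ref{sec:labels}.

\paragraph{Related work.}
Hatami and Hatami~\cite{HH} refuted the Implicit Graph Conjecture with factorial families that need labels of $\Omega(n^{1/2-\delta})$ bits, for any fixed $\delta>0$, and asked whether the exponent $1/2$ can be raised. Alon~\cite{Alon} proved an upper bound of $O(n^{1-1/d}\log n)$, with $d$ depending on the family; to our knowledge this was the best general bound. He asked whether $O(\sqrt n\log n)$ bits always suffice. Theorem~\ref{thm:size} shows that they do, and that they can be necessary even for randomized sketches. Our lower bounds use sparse random matrices as in~\cite{HHH}, and the count of decoders from~\cite{HH}. The gains come from a sharp count of submatrices, and from choosing all hard matrices inside one host matrix. Related subgraph counts were used for monotone families in~\cite{BDSZZ}.

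Sylvester, Zamaraev, and Zhukovskii~\cite{SZZ}, improving on~\cite{BDSZ}, recently proved that small families have linear neighborhood complexity. They also showed that speed $(k!)^{1+\epsilon}$ gives neighborhood complexity $k^{1+\epsilon+o(1)}$. Theorem~\ref{thm:shatter} is a quantitative version that covers all growth rates. It shares their strategy of counting extensions of a core with few automorphisms, but constructs the core differently.

Dreier, Gajarsk\'y, and Pilipczuk~\cite{DGP} gave bounded-depth representations for monadically stable families of linear neighborhood complexity. Small families are monadically dependent~\cite{DMT}, so the case of bounded $f$ in Theorem~\ref{thm:main}~(ii) should also follow from~\cite{SZZ,DGP}, and we claim no priority for that case. For unbounded $f$ we need a nearly linear dependence on the neighborhood complexity, assuming only stability. We obtain it from a variant of Welzl's spanning trees of low crossing number~\cite{Welzl}, in which stability removes the dependence on $n$.

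\section{Preliminaries}

Logarithms are binary, and $[n]=\{1,\dots,n\}$. We view each row of a matrix as a vector indexed by the columns, and vice versa. The \emph{trace} of a vector on a set of coordinates is its restriction to that set. A matrix is \emph{$K$-linear} if its rows have at most $K|Y|$ distinct traces on every nonempty set $Y$ of columns.

The \emph{VC dimension} of $P\subseteq\{0,1\}^Y$ is the size of a largest set of coordinates on which all possible traces occur. The \emph{Littlestone dimension} is defined recursively. We have $\Ldim(P)\ge0$ when $P$ is nonempty, and $\Ldim(P)\ge j+1$ when, for some $y\in Y$, both sets $P_{y,b}=\{u\in P:u(y)=b\}$, $b\in\{0,1\}$, have Littlestone dimension at least $j$. It is monotone under inclusion, is at least the VC dimension, and is zero exactly for singletons. The definition gives two more facts for nonempty $P$.
\begin{enumerate}[label=(L\arabic*)]
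\item For every $y$, at most one of $P_{y,0},P_{y,1}$ has the same Littlestone dimension as $P$.
\item Some subset of $P$ of size at most $2^{\Ldim(P)}$ has the same Littlestone dimension as $P$.
\end{enumerate}
The dimensions of a matrix are those of its set of rows. We use two classical results.

\begin{theorem}[Shelah; see Hodges~\cite{Hodges}]\label{thm:shelah}
For every $k$ there is an $\ell$ such that, if $\GT_k$ is not a submatrix of $M$, then $M$ and $M^T$ have Littlestone dimension at most $\ell$.
\end{theorem}

The \emph{one-inclusion graph} of $P\subseteq\{0,1\}^Y$ joins two vectors of $P$ when they differ in exactly one coordinate, called the \emph{direction} of the edge.

\begin{theorem}[Haussler, Littlestone, and Warmuth~\cite{HLW}; see also~\cite{Haussler}]\label{thm:orient}
If $P$ has VC dimension at most $d$, then its one-inclusion graph has an orientation with all out-degrees at most $d$.
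\end{theorem}

For non-negative weights $\nu$ on the columns, let $|\nu|$ be the total weight, and let $\dist_\nu(u,u')$ be the weight of the columns on which $u$ and $u'$ differ. We need the following form of Haussler's packing lemma~\cite{Haussler}. We include the standard proof to display the dependence on $K$.

\begin{lemma}\label{lem:packing}
Let $M$ be $K$-linear with VC dimension at most $d$, where $d\ge1$. If $X$ is a set of rows at pairwise $\nu$-distance at least $\delta>0$, then $|X|\le\max\{1,\,8dK|\nu|/\delta\}$.
\end{lemma}

\begin{proof}
Assume $|X|\ge2$ and $|\nu|=1$, so that $\delta\le 1$. Let $t=\lceil 4d/\delta\rceil$. Draw $y_1,\dots,y_t$ independently from $\nu$, and draw $u\in X$ uniformly. Let $u_i$ be uniform among the rows of $X$ that agree with $u$ on every $y_j$ with $j\ne i$. By symmetry, $p=\Pr[u(y_i)\ne u_i(y_i)]$ does not depend on $i$.

Given the sample, weight each trace of $X$ in $\{0,1\}^t$ by its probability, and orient the one-inclusion graph of these traces by Theorem~\ref{thm:orient}. An edge whose tail and head have weights $w$ and $w'$ contributes $2ww'/(w+w')\le 2w$ to $\sum_i\Pr[u(y_i)\ne u_i(y_i)]$. Hence $p\le 2d/t\le\delta/2$. On the other hand, $(u,u_t)$ is independent of $y_t$, so
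\[
p\ge\delta\Pr[u\ne u_t]\ge\delta\bigl(1-K(t-1)/|X|\bigr).
\]
It follows that $|X|\le 2K(t-1)\le 8dK/\delta$.
\end{proof}

The next proposition transfers our upper bounds to graphs. The label of a vertex is then the pair formed by its row label and its column label.

\begin{proposition}\label{prop:graphs}
Let $\cG$ be a hereditary graph family with at most $k!\,(Cf(k))^k$ graphs on the vertex set $[k]$, where $C\ge1$. Then the closure of its adjacency matrices has growth $O(f)$.
\end{proposition}

\begin{proof}
Let $k=a+b$. An $a\times b$ submatrix is determined by the partial matching that records which rows and columns are the same vertex, together with the graph induced on the vertices involved. So the number of submatrices is at most
\[
\sum_j\binom aj\binom bj j!\,(k-j)!\,(Cf(k))^k\le 2^kk!\,(Cf(k))^k\le a!\,b!\,(4Cf(k))^k.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:size}}\label{sec:main}

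All the lower bounds come from one random construction.

\begin{theorem}\label{thm:random}
Let $f$ be regular, $r=r_f(n)$, and $f^*(x)=\max_{1\le y\le x}f(y)/y$. For all large $n$ there are an $n\times n$ matrix $H_n$ and a set $\cM_n$ of $n\times n$ matrices with the following properties.
\begin{enumerate}
\item $\RR(H_n)\ge\log r-6$, and the closure of the matrices $H_n$ is stable and has growth $O(f)$.
\item Every sketch for $\cM_n$ has $\Omega(r)$ bits, and the closure of $\bigcup_n\cM_n$ is stable and has growth $O\bigl(f\cdot2^{\sqrt{f^*}}\bigr)$.
\end{enumerate}
\end{theorem}

For the upper bounds we pass from growth to traces, and then from traces to protocols.

\begin{theorem}\label{thm:shatter}
Let $d\ge1$ and $s\ge2$ be integers, and let $M$ be a matrix with at most $n$ rows and VC dimension at most $d$. Suppose that $M$ has at most $a!\,b!\,s^{a+b}$ distinct $a\times b$ submatrices whenever $a+b\le n/s$. Then $M$ is $K$-linear with $K=O(ds\log(ds))$.
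\end{theorem}

\begin{theorem}\label{thm:protocol}
Let $\ell\ge1$ and $K\ge2$. If $M$ and $M^T$ are $K$-linear and have Littlestone dimension at most $\ell$, then
\[
\RR(M)\le\log K+O_\ell(\sqrt{\log K}).
\]
Moreover, the set of all such matrices has a sketch with $O_\ell(K\log K)$ bits.
\end{theorem}

The last ingredient does not involve stability.

\begin{theorem}\label{thm:labels}
Let $\cC$ be hereditary with $|\cC_{k,k}|\le2^{h(k)}$ for all $k$, where $h(k)/k$ is non-decreasing and at least $1$. Then $\LL_\cC(n)=O\bigl(h(\lceil\sqrt n\rceil)\bigr)$.
\end{theorem}

With $h(k)=O(k^{1+\epsilon})$ this gives labels of $O(n^{(1+\epsilon)/2})$ bits. This also answers the second question in~\cite{Alon}, which asks for $O(n^{2/3}\log n)$ bits at speed $2^{k^{1+\epsilon}}$ when $\epsilon$ is small.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), take $M_n=H_n$ for large $n$, and the zero matrix otherwise. Finitely many matrices affect neither stability nor growth.

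For (ii), let $C$ be the constant in the growth bound, and let $\ell\ge1$ be given by Theorem~\ref{thm:shelah}. Let $M\in\cC_{n,n}$ and $s=\lceil Cr\rceil$. If $a+b\le n/s$, then $a+b\le m$ by~\eqref{eq:r}, and so $Cf(a+b)\le s$. By Theorem~\ref{thm:shatter} with $d=\ell$, both $M$ and $M^T$ are $K$-linear with $K=O(r\log r)$. Now apply Theorem~\ref{thm:protocol}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
If $f$ is bounded then so is $r$, and Theorem~\ref{thm:main}~(ii) applies. Otherwise choose $0=t_0<t_1<\cdots$ with $t_{i+1}\ge2t_i$ and $\log f(2^{t_i})\ge i+2$ for $i\ge1$. The piecewise linear function $\lambda$ with $\lambda(t_i)=i+1$ is concave and positive, so $\lambda(t)/t$ is non-increasing. Hence $f_0(x)=2^{\lambda(\log x)}$ is regular and unbounded, and $f_0(x)\le f(x)$ for large $x$. Regular functions are polynomially bounded, so Theorem~\ref{thm:main}~(i) applied to $f_0$ gives a counter-example of growth $O(f)$.
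\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
For (i), let $\epsilon=(c-2)/2$, and let $f(x)=\epsilon^2x\log^2x$ for large $x$. This function is regular. By~\eqref{eq:r} we have $\sqrt n=\epsilon m\log m$, so $r=\epsilon\sqrt n\log m=\Theta(\sqrt n\log n)$. Also $2^{\sqrt{f^*(x)}}=x^\epsilon$ for large $x$. The family in Theorem~\ref{thm:random}~(ii) therefore has growth $O(x^{1+\epsilon}\log^2x)$, which is $O(x^{c-1})$.

Part (ii) is Theorem~\ref{thm:labels} with $h(k)=Ck\log(2k)$ for a suitable constant $C$. In (iii), the upper bound follows from Theorem~\ref{thm:protocol} with $K=O(r\log r)$, as above. The lower bound follows from Theorem~\ref{thm:random}~(ii), since $f^*$ is bounded.
\end{proof}

\section{Proof of Theorem~\ref{thm:random}}\label{sec:random}

Put $g(x)=xf(x)$ and $c(x)=\log g(x)/\log x$. Fix $x_0\ge2$ beyond which $c(x)$ is non-increasing; in particular $g(x)=x^{O(1)}$. We only consider $n$ with $m=m_f(n)\ge x_0$. Note that $n=g(m)=m^{c(m)}$, and that $m\to\infty$ with $n$.

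Let $H_n$ be an $n\times n$ matrix with independent entries, each equal to $1$ with probability $1/m$. Write $|F|$ for the number of ones in a matrix $F$, and say that $F'$ \emph{dominates} $F$ if $F\le F'$ entrywise. Each property below fails with a summable probability. By the Borel--Cantelli lemma, we can fix an outcome in which all of them hold with finitely many exceptions.

\paragraph{Verifying stability:}
Let $t=\lceil4c(x_0)\rceil$. The probability that $H_n$ has an all-one $t\times t$ submatrix is at most $n^{2t}m^{-t^2}\le n^{-2t}$. So for large $n$, no matrix dominated by $H_n$ contains $\GT_{2t}$.

\paragraph{Lower-bounding $\RR(H_n)$:}
By the Chernoff bound, $0.9rn\le|H_n|\le1.1rn$ except with probability $2^{-\Omega(n)}$. Let $\xi$ be the number of ones in a fixed rectangle $A\times B$, and let $\mu=|A||B|/m$. Since $1-e^{-0.2}\ge0.18$, we have $\E e^{-0.2\xi}\le e^{-0.18\mu}$, and hence
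\[
\Pr[\xi\le0.9\mu-10n]\le e^{-2n}.
\]
There are at most $4^n$ rectangles. So for large $n$, every rectangle contains at least $0.9|A||B|/m-10n$ ones.

Consider a randomized protocol for $H_n$ of cost $\gamma$, and let $Z$ be the random set of inputs on which it outputs $0$. This set is a disjoint union of at most $2^\gamma$ rectangles, so it contains at least $0.9|Z|/m-10n2^\gamma$ ones. By correctness, the expected number of ones in $Z$ is at most $|H_n|/3\le0.37rn$, while $\E|Z|\ge\frac23(n^2-|H_n|)\ge0.6n^2$ for large $n$. Therefore $0.37rn\ge0.54rn-10n2^\gamma$, which gives $2^\gamma\ge r/64$.

\paragraph{Bounding the growth:}
Let $k=a+b\ge x_0$. Let $\cS_{a,b}$ be the set of $a\times b$ matrices that are dominated by a submatrix of some $H_n$ with $m_f(n)\ge k$. We claim that every $a\times b$ matrix $F$ satisfies
\begin{equation}\label{eq:appear}
\Pr[F\in\cS_{a,b}]\le k^{c(k)(k+2)-|F|}.
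\end{equation}
This is trivial unless the exponent is negative. In that case, for $m=m_f(n)\ge k$ we have $n\le m^{c(k)}$, so the probability that a submatrix of $H_n$ dominates $F$ is at most
\[
n^km^{-|F|}\le n^{-2}m^{c(k)(k+2)-|F|}\le n^{-2}k^{c(k)(k+2)-|F|}.
\]
Summing over $n\ge2$ proves~\eqref{eq:appear}. Summing~\eqref{eq:appear} over $F$ gives
\begin{equation}\label{eq:S}
\E|\cS_{a,b}|\le g(k)^{k+2}(1+1/k)^{ab}\le g(k)^{k+2}e^{k/4}.
\end{equation}

The remaining values of $n$ have $m_f(n)<k$, and so $n<g(k)$. For these, let $D_{n,a,b}$ be the number of $a\times b$ matrices dominated by a submatrix of $H_n$. Then
\begin{equation}\label{eq:D}
\E D_{n,a,b}\le n^k(1+1/m)^{ab}\le g(k)^k2^{k^2/m}.
\end{equation}
For a given $k$, the probability that some $|\cS_{a,b}|$ or some $D_{n,a,b}$ exceeds $2^k$ times its bound in~\eqref{eq:S} or~\eqref{eq:D} is at most $k(1+g(k))2^{-k}$. This is summable, so we may assume that it does not happen for large $k$.

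Each $H_n$ has at most $n^k$ submatrices of shape $a\times b$. Thus the closure of the matrices $H_n$ has at most
\[
|\cS_{a,b}|+g(k)^{k+1}\le2^{O(k)}g(k)^k
\]
members of this shape. Since $k^k\le(2e)^ka!\,b!$, its growth is $O(f)$. This proves (i).

\paragraph{Constructing $\cM_n$:}
Let $w=|H_n|$ and $s=\lfloor w/(100n)\rfloor$. Suppose that an $s$-bit decoder $U$ can be used to sketch a matrix $M\le H_n$. By averaging, there are fixed labels with which $U$ agrees with $M$ on at least $2w/3$ of the $w$ positions where $H_n$ is $1$. For fixed $U$ and a uniformly random $M\le H_n$, Hoeffding's inequality bounds the probability that such labels exist by
\[
2^{2sn}e^{-w/18}\le2^{-w/20}\le1/4 .
\]
There are $2^{4^s}$ decoders. If we draw $4^s$ matrices $M\le H_n$ independently, then the probability that some decoder serves all of them is at most $2^{4^s}4^{-4^s}<1$. So there is a set $\cM_n$ of at most $4^s\le2^r$ matrices dominated by $H_n$ for which every sketch has more than $s$ bits, and hence at least $w/(100n)=\Omega(r)$ bits.

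The closure of $\bigcup_n\cM_n$ is stable, as shown above. Its $a\times b$ members arising from $m_f(n)\ge k$ lie in $\cS_{a,b}$. Each of the fewer than $g(k)$ other values of $n$ contributes at most
\[
\min\{2^rn^k,\,D_{n,a,b}\}\le2^kg(k)^k\,2^{\min\{r,\,k^2/m\}}
\]
members. Finally, $\min\{r,k^2/m\}\le k\sqrt{r/m}\le k\sqrt{f^*(k)}$, because $r=f(m)$ and $m<k$. This proves (ii). \qed

\section{Proof of Theorem~\ref{thm:shatter}}\label{sec:shatter}

Let $t$ be the least positive integer with
\begin{equation}\label{eq:t}
2^t>\bigl(64d^2(t+2)\bigr)^2s^6,
\end{equation}
and let $K=4d(t+2)s$. Then $t=O(\log(ds))$. Suppose that $M$ is not $K$-linear, and choose a minimal nonempty set $Y$ of columns on which the rows have more than $K|Y|$ traces. Then $2\le|Y|<n/K$. Delete the other columns and keep one row for each trace, so that the rows form a set $\cF\subseteq\{0,1\}^Y$. By minimality, deleting any one coordinate lowers the number of traces by more than $K$. Hence the one-inclusion graph of $\cF$ has more than $K$ edges in every direction.

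\begin{lemma}\label{lem:witness}
For every nonempty $A\subseteq Y$ there is a set $\cW\subseteq\cF$ of at least $K|A|/d$ rows, at most $dK$ of which have any given trace on $A$.
\end{lemma}

\begin{proof}
Orient the one-inclusion graph of the traces of $\cF$ on $A$ by Theorem~\ref{thm:orient}. For each $y\in A$, take $K$ edges of $\cF$ in direction $y$; these are pairwise disjoint. Each projects to an edge between two traces on $A$. Select the endpoint that projects to the tail, and let $\cW$ be the set of selected rows.

A trace is a tail in at most $d$ directions. So at most $dK$ selections have a given trace, and each row is selected at most $d$ times. There are $K|A|$ selections in total.
\end{proof}

\paragraph{Finding a core:}
For $X\subseteq\cF$ and $A\subseteq Y$, let $\aut(X,A)$ be the number of pairs of permutations of $X$ and $A$ that preserve all entries. Call $(X,A)$ a \emph{core} if $A\ne\emptyset$, $|X|\le|A|$, and $\aut(X,A)\le(16dK)^{|A|}$. A single column with $X=\emptyset$ is a core. Choose a core with $p=|A|$ as large as possible, and let $\cW$ be given by Lemma~\ref{lem:witness}.

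Let $B\subseteq Y\setminus A$ be a largest set of at most $p$ columns with distinct traces on $\cW$. By adding one distinguishing row at a time, we find $Z\subseteq\cW$ with $|Z|\le p$ on which the columns of $B$ still have distinct traces. Put $X'=X\cup Z$ and $A'=A\cup B$. Both sets have size at most $2p$.

The automorphisms of $(X',A')$ send $(X,A)$ to at most $2^{4p}$ pairs of sets. Those that preserve $X$ and $A$ restrict to automorphisms of $(X,A)$. Those that fix $X$ and $A$ pointwise permute $Z\setminus X$ while preserving traces on $A$. This can be done in at most $(dK)^p$ ways, and it determines the action on $B$. Therefore
\begin{equation}\label{eq:aut}
\aut(X',A')\le2^{4p}(16dK)^p(dK)^p=(16dK)^{2p}.
\end{equation}
If $|B|=p$, then $(X',A')$ is a larger core. So $|B|<p$, and every column of $Y\setminus A$ has the same trace on $\cW$ as a column of $B$. It follows that the rows of $\cW$ have distinct traces on $A'$.

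\paragraph{Counting submatrices:}
Form submatrices whose columns are $A'$ in any order, and whose rows are $X'$ in any order followed by $tp$ distinct rows of $\cW\setminus X'$. The first $|X'|$ rows give $|X'|!\,|A'|!/\aut(X',A')$ distinct matrices; fix one pair of orders for each. Since $|\cW|\ge4(t+2)sp$, there are at least $2(t+2)sp$ choices for each further row, and different choices give different matrices. By~\eqref{eq:aut}, the number of distinct submatrices obtained is at least
\[
|X'|!\,|A'|!\,(16dK)^{-2p}\bigl(2(t+2)sp\bigr)^{tp}.
\]
Their dimensions $a=|X'|+tp$ and $b=|A'|$ satisfy $a+b\le(t+4)p\le(t+4)n/K\le n/s$. By hypothesis, their number is at most
\[
a!\,b!\,s^{a+b}\le|X'|!\,\bigl((t+2)p\bigr)^{tp}\,|A'|!\,s^{(t+4)p}.
\]
Comparing the two bounds gives $2^t\le(16dK)^2s^4$, which contradicts~\eqref{eq:t}. \qed

\section{Proof of Theorem~\ref{thm:protocol}}\label{sec:protocol}

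We may assume that the rows of $M$ are distinct. Fix a probability distribution $\nu$ on the columns with full support, and measure distances by $\dist_\nu$. Choose sets of rows $X_0\subseteq X_1\subseteq\cdots$, where $X_j$ is maximal subject to having all pairwise distances greater than $2^{-j}$. Then $|X_0|=1$, every row is within distance $2^{-j}$ of $X_j$, and $X_J$ contains all rows for some $J$.

Lemma~\ref{lem:packing} gives $2^{-j}|X_j|\le8\ell K$ for each $j$. The key point is that the sum over all scales is only slightly larger.

\begin{lemma}\label{lem:scales}
The sum $\Sigma=\sum_{j\ge0}2^{-j}|X_j|$ is $O_\ell(K\log K)$.
\end{lemma}

\begin{proof}
Let $\alpha=\lceil\log(16\ell K^2)\rceil$. For a column $v$, let $C_j(v)$ be the set of columns that agree with $v$ on $X_j$, viewed as vectors indexed by all rows. Define
\[
V_j=\{v:\Ldim C_{j+\alpha}(v)<\Ldim C_j(v)\}.
\]
The sequence $\Ldim C_j(v)$ is non-increasing and lies between $0$ and $\ell$. So each $v$ belongs to $V_j$ for at most $\ell$ values of $j$ in each residue class modulo $\alpha$, and $\sum_j\nu(V_j)\le\alpha\ell$.

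By (L1), two columns outside $V_j$ that agree on $X_j$ also agree on $X_{j+\alpha}$. Among the columns outside $V_j$, choose one representative for each trace on $X_j$. There are at most $K|X_j|$ representatives, since $M^T$ is $K$-linear. Let $\nu'$ equal $\nu$ on $V_j$, equal $2^{-j-\alpha}$ on each representative, and vanish elsewhere.

Two rows of $X_{j+\alpha}$ either differ on a representative, or differ only inside $V_j$. In both cases their $\nu'$-distance is at least $2^{-j-\alpha}$. Lemma~\ref{lem:packing} now gives
\[
2^{-j-\alpha}|X_{j+\alpha}|\le2^{-j-\alpha}+8\ell K\,\nu(V_j)+8\ell K^22^{-\alpha}\cdot2^{-j}|X_j|.
\]
Sum over $j\ge0$, and bound each of the first $\alpha$ terms of $\Sigma$ by $8\ell K$. We obtain
\[
\Sigma\le8\ell K\alpha+1+8\ell^2K\alpha+\Sigma/2 .
\]
Since $\Sigma$ is finite, the lemma follows.
\end{proof}

A \emph{row tree} is a rooted tree of depth at most $\ell$, in which every node $z$ carries a Boolean vector $c_z$ indexed by the columns, and every row of $M$ is the vector of a leaf. A column $v$ \emph{crosses} an edge $zz'$ if $c_z(v)\ne c_{z'}(v)$.

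\begin{lemma}\label{lem:tree}
There is a number $W=O_\ell(K\log K)$, depending only on $\ell$ and $K$, and a distribution over row trees under which every column crosses at most $W$ edges in expectation.
\end{lemma}

\begin{proof}
We first construct a tree for the fixed distribution $\nu$. Map each row of $X_{j+1}$ to a nearest row of $X_j$. The fibers of the composed maps $X_J\to X_j$ form nested partitions $\cP_0,\dots,\cP_J$ of the rows. The partition $\cP_j$ has at most $|X_j|$ parts, each of diameter at most $2^{2-j}$. These parts are the nodes of a rooted tree whose leaves are singletons.

Keep the root, and keep every part whose Littlestone dimension is smaller than that of its parent. Join each kept part to its nearest kept proper ancestor. The resulting tree has depth at most $\ell$, and every singleton $\{u\}$ occurs as a leaf. For a kept part $Q$, let $c_Q(v)$ be the bit $b$ for which $\Ldim Q_{v,b}=\Ldim Q$, or $0$ if there is no such bit. This is the prediction rule of Littlestone~\cite{Littlestone}. It is well defined by (L1), and $c_{\{u\}}=u$.

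If $P\subseteq Q$, $\Ldim P=\Ldim Q$, and $u\in P$, then
\begin{equation}\label{eq:center}
\dist_\nu(c_Q,u)\le2^\ell\diam(P).
\end{equation}
Indeed, (L2) gives at most $2^\ell$ rows of $P$ with the same Littlestone dimension as $Q$. At any column where all of them agree with $u$, so does $c_Q$.

Consider an edge from $Q$ to a kept part $Q'\in\cP_{j+1}$, and let $P\in\cP_j$ be the original parent of $Q'$. Then $P\subseteq Q$ and $\Ldim P=\Ldim Q$. Applying~\eqref{eq:center} twice with some $u\in Q'$ gives
\[
\dist_\nu(c_Q,c_{Q'})\le2^\ell\diam(P)+2^\ell\diam(Q')\le2^{\ell+3-j}.
\]
Hence a column drawn from $\nu$ crosses at most $\sum_j2^{\ell+3-j}|X_{j+1}|\le2^{\ell+4}\Sigma$ edges in expectation. By Lemma~\ref{lem:scales}, this is at most some $W=O_\ell(K\log K)$ that is independent of $\nu$.

The kept parts are distinct sets of rows, so only finitely many trees arise as $\nu$ varies. By continuity, the bound extends to distributions without full support. The minimax theorem completes the proof.
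\end{proof}

\paragraph{The sketch:}
Draw a tree from Lemma~\ref{lem:tree}, and hash its edges independently and uniformly into $[q]$, where $q=\lceil3\ell W\rceil$. A row stores the hash values of the at most $\ell$ edges on its path from the root. A column $v$ stores $c_{\mathrm{root}}(v)$, and a $q$-bit vector marking the hash values of the edges it crosses. The decoder flips $c_{\mathrm{root}}(v)$ once for each entry of the row's list that is marked. It can err only if an uncrossed edge of the path collides with a crossed edge. This has probability at most $\ell W/q\le1/3$, and the labels have $O_\ell(W)$ bits.

\paragraph{The protocol:}
The players draw a tree from Lemma~\ref{lem:tree}. Let $T_v$ be the smallest subtree containing the root and all edges crossed by Bob's column $v$. By Markov's inequality, $T_v$ has at most $N=1+10\ell W$ nodes with probability at least $9/10$. Otherwise Bob gives up. If $z$ is the last node of $T_v$ on the path from the root to Alice's row $u$, then $M(u,v)=c_z(v)$.

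The players find $z$ by descending from the root. They send hash values in blocks, as in interactive compression~\cite{BR}. Let $h=\lceil\sqrt{\log N}\rceil+\ell+10$, and give every node a public random bit string. At the start of a stage, Bob is at a node $z$ whose subtree in $T_v$ has $S$ nodes. Alice says whether her path has ended, in which case Bob outputs $c_z(v)$. Otherwise let $z'$ be her next node. In round $i=1,2,\dots$ of the stage, they do the following.
\begin{enumerate}[label=\arabic*.]
\item Alice extends her transmission of the string of $z'$ to its first $(i+1)h$ bits.
\item Bob's \emph{candidates} are the children of $z$ in $T_v$ whose subtrees in $T_v$ have at least $2^{-ih}S$ nodes. If the string of a candidate matches, he moves to such a candidate and a new stage begins. If none matches and $2^{ih}\ge S$, he outputs $c_z(v)$. Otherwise the stage continues. He announces the outcome with two bits.
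\end{enumerate}

Suppose that a stage has $i\ge2$ rounds. If it ends in a move, then the chosen child was not a candidate in round $i-1$, so $S$ decreases by a factor of at least $2^{(i-1)h}$. If it ends in an output, then $2^{(i-1)h}<S$. Summing over the stages gives $\sum(i-1)h\le\log N$. At most $\ell$ stages have any rounds. Thus there are at most $\ell+(\log N)/h\le h$ rounds in total, and the cost is at most
\[
\log N+2\ell h+O(h)=\log K+O_\ell(\sqrt{\log K}).
\]

If no candidate other than $z'$ ever matches, the output is correct, because all children of $z$ in $T_v$ are candidates once $2^{ih}\ge S$. Round $i$ has at most $2^{ih}$ candidates, so it produces a false match with probability at most $2^{-h}$. A union bound over the rounds of the error-free execution shows that the total error is at most $1/10+h2^{-h}<1/3$. \qed

\section{Proof of Theorem~\ref{thm:labels}}\label{sec:labels}

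Let $n\ge2$, $k=\lceil\sqrt n\rceil$, and $h=h(k)$. We will show that
\begin{equation}\label{eq:rec}
\LL_\cC(n)\le\LL_\cC(\lfloor n/2\rfloor)+O(h).
\end{equation}
This suffices: since $h(j)/j$ is non-decreasing, iterating~\eqref{eq:rec} gives
\[
\LL_\cC(n)\le O(h/k)\sum_{0\le j\le\log n}\bigl\lceil\sqrt{n/2^j}\bigr\rceil=O(h).
\]
The idea is that a typical entry can be predicted from a $k\times k$ submatrix around it, and that two labels are long enough to describe the rest of this submatrix.

\paragraph{Predicting an entry:}
The \emph{context} of a $k\times k$ matrix $F$ consists of all its entries except $F_{kk}$. A \emph{predictor} $q$ assigns a number in $(0,1)$ to every context. If it assigns $p$ to the context of $F$, then its \emph{loss} on $F$ is $\log\frac1p$ when $F_{kk}=1$, and $\log\frac1{1-p}$ when $F_{kk}=0$. For $M\in\cC_{n,n}$, let $\Lambda_M(q)$ be the expected loss on a uniformly random $k\times k$ submatrix of $M$.

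Draw $M$ from an arbitrary distribution on $\cC_{n,n}$, and let $F$ be a uniformly random $k\times k$ submatrix of it. The infimum of $\E_M\Lambda_M(q)$ over $q$ is the conditional entropy of $F_{kk}$ given its context. The distribution of $F$ is supported on $\cC_{k,k}$ and is invariant under row and column permutations. Conditioning reduces entropy, so the chain rule gives
\[
k^2\,\mathrm H(F_{kk}\mid\text{context})=\sum_{i,j}\mathrm H(F_{ij}\mid\text{all other entries})\le\mathrm H(F)\le h.
\]
The finitely many functions $\Lambda_M$ are convex on the convex set of predictors. By the minimax theorem for convex functions, $\inf_q\max_M\Lambda_M(q)\le h/k^2$. Fix a predictor $q$ with $\Lambda_M(q)\le2h/k^2$ for every $M\in\cC_{n,n}$.

For each $M$, averaging gives sequences $S$ and $T$ of $k-1$ rows and $k-1$ columns with the following property. If $\lambda_{uv}$ is the loss on $M[(S,u),(T,v)]$, then
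\[
\sum_{u\notin S,\ v\notin T}\lambda_{uv}\le 2hn^2/k^2\le2hn.
\]
Let $q_{uv}$ be the prediction on that submatrix. Call a row $u\notin S$ \emph{good} if $\sum_{v\notin T}\lambda_{uv}\le4h$, and \emph{bad} otherwise. Define good and bad columns in the same way. At most $\lfloor n/2\rfloor$ rows and at most $\lfloor n/2\rfloor$ columns are bad.

\paragraph{Encoding good rows and columns:}
We use rejection sampling (compare~\cite{HJMR}), in a form that lets the decoder recover one entry from the prediction for that entry alone. Let $I=\lceil3n^22^{4h}\rceil$, and draw independent uniform numbers $Z_{i,j}\in[0,1]$ for $i\in[I]$ and $j\in[n]$. Say that $i$ \emph{encodes} the row $u$ of $M$ if
\[
M(u,v)=1\iff Z_{i,v}<q_{uv}\qquad\text{for all }v\notin T.
\]
For a good row this has probability $2^{-\sum_v\lambda_{uv}}\ge2^{-4h}$. So the probability that no index encodes it is at most $e^{-3n^2}$. The same holds for good columns, using $Z_{i,u}$. There are at most $2n2^{n^2}<e^{3n^2}$ choices of a matrix together with a row or column. We can therefore fix one table $Z$ for which every good row and every good column of every $M\in\cC_{n,n}$ is encoded by some index. The decoder knows $q$ and $Z$.

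\paragraph{The labels:}
Choose a $\lfloor n/2\rfloor\times\lfloor n/2\rfloor$ submatrix of $M$ containing all bad rows and columns. It belongs to $\cC$, so it has labels of $\LL_\cC(\lfloor n/2\rfloor)$ bits. The label of a row $u$ of $M$ consists of:
\begin{enumerate}[label=\arabic*.]
\item the number $u$, whether it is good or bad, and its position in $S$ if it belongs to $S$;
\item the matrix $M[S,T]$ and the vector $M[u,T]$;
\item an index that encodes $u$ if it is good, or its label in the smaller matrix if it is bad.
\end{enumerate}
Columns are labeled symmetrically. The matrix $M[S,T]$ is a corner of a member of $\cC_{k,k}$, so there are at most $2^h$ possibilities for it. Apart from the recursive part, a label therefore has $O(h+k+\log n)=O(h)$ bits.

If $u\in S$ or $v\in T$, then $M(u,v)$ can be read from $M[S,v]$ or $M[u,T]$. Otherwise the two labels determine the context of $M[(S,u),(T,v)]$, and hence $q_{uv}$. If $u$ or $v$ is good, its index gives $M(u,v)$ by one comparison with the table $Z$. If both are bad, the decoder uses their labels in the smaller matrix. This proves~\eqref{eq:rec}. \qed

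\end{document}
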